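\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage{fullpage}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Pseudosections of families over rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a smooth, projective, rationally connected complex variety and let $\pi: X \to B$ be a projective morphism. If $\pi$ has a section over every rational curve in $B$, we show that $X$ contains a subvariety that dominates $B$ with rationally connected general fiber. Hence, the test curves in the theorem of Graber, Harris, Mazur and Starr \cite{GHMS} can be chosen rational exactly when the base is rationally connected. As applications, we show that surjectivity of $\pi$ on points over the function field of one curve implies surjectivity over the function field of every curve, and we characterize the actions of finite groups that preserve a rationally connected subvariety.
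\end{abstract}

\maketitle

\section{Introduction}
Rational connectivity governs the existence of sections of families of varieties over curves. Graber, Harris and Starr \cite{GHS} proved that a family of rationally connected varieties over a curve has a section. Graber, Harris, Mazur and Starr \cite{GHMS} proved a converse: a family over a base of any dimension that has a section over every curve contains a subfamily of rationally connected varieties. They test the family on curves whose genus grows with the dimension of the fibers. This leaves open the problem of deciding over which bases rational curves suffice. In this paper, we show that the answer is precisely the rationally connected ones. We work over $\CC$.

Let $B$ be a smooth projective variety of positive dimension. A {\em family over $B$} is a morphism $\pi: X \to B$ from a reduced projective scheme, and its {\em relative dimension} is the dimension of its generic fiber. A {\em pseudosection} is an irreducible subvariety $Z \subset X$ that dominates $B$ and whose general fiber over $B$ is irreducible and rationally connected. A point is rationally connected, so every rational section is a pseudosection. A morphism $f: C \to B$ {\em lifts} to $X$ if $f = \pi g$ for some morphism $g: C \to X$. We prove the following.

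\begin{theorem*}
Let $B$ be rationally connected. There is a curve class $\beta$ on $B$ and, for every $d \geq 0$, an irreducible family $M_d$ of very free rational curves of class $\binom{d+2}{2}\beta$ such that the following are equivalent for every family $\pi: X \to B$ of relative dimension at most $d$.
\begin{enumerate}
\item A very general member of $M_d$ lifts to $X$.
\item Every morphism $\PP^1 \to B$ lifts to $X$.
\item The family $\pi$ has a pseudosection.
\end{enumerate}
\end{theorem*}

If $B$ is not rationally connected, then no family of rational curves has this property, even when $d=0$ (see Proposition \ref{prop-converse}). We do not claim that the degree of $M_d$ is the smallest possible.

The theorem has a Diophantine interpretation. By \cite{GHMS}, a pseudosection exists if and only if $X(K) \to B(K)$ is surjective for the function field $K$ of every curve. Over a rationally connected base, any one of these fields is enough.

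\begin{corollary*}
Let $B$ be rationally connected and let $K$ be the function field of a complex curve. A family $X \to B$ is surjective on $K$-points if and only if it has a pseudosection.
\end{corollary*}

Our second application concerns a finite group $G$ acting on a projective variety $Y$. We show that every $G$-Galois cover of $\PP^1$ maps equivariantly to $Y$ if and only if $Y$ contains a $G$-invariant rationally connected subvariety (see Corollary \ref{cor-equivariant}). Here the base is the quotient of a representation of $G$, which need not be stably rational \cite{Saltman}.

For a fixed generically finite family, the existence of a rational curve that detects sections follows from Koll\'ar's theorem on fundamental groups of open subsets of rationally connected varieties \cite{KollarPi1}. For families of abelian varieties, Graber and Starr \cite{GraberStarr} showed that preimages of conics in projective space can serve as test curves.

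We follow the induction on the relative dimension in \cite{GHMS}. The main step there is to attach triangles of curves to a given test curve. When the fibers are not uniruled, the lifts of a curve through a given very general point are isolated, so they define a multivalued parallel transport. If this transport closes up around triangles, then it comes from a rational section. A degeneration of a rational curve contains no loops, so this argument is not available in genus zero. We show that along rational curves the transport is automatically integrable. This is the content of the next statement, which is made precise in Theorem \ref{thm-integrable}.

\begin{theorem*}
Let $\pi: X \to B$ be a surjective morphism of smooth projective varieties whose general fibers are not uniruled. Let $M$ be a component of the space of very free rational curves on $B$. Suppose that a general member of $M$ lifts through a general point of $X$ lying above it. Then $X$ contains a subvariety, generically finite over $B$, to which the general member of $M$ lifts.
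\end{theorem*}

This is a nonlinear analogue of the theorem of Biswas and dos Santos \cite{BiswasDosSantos} that a vector bundle on a rationally connected variety is trivial if it is trivial on every rational curve. To prove it, we show that a failure of integrability produces a rationally connected variety $Y$ over $B$ whose relative canonical class is pseudoeffective and has degree zero on a very free curve. A theorem of Ottem \cite{Ottem} makes a multiple of this class effective. Hodge theory then yields a nonzero holomorphic form on a rationally connected cover of $Y$, which is impossible.

\subsection*{Organization of the paper} In \S \ref{sec-prelim}, we recall the facts we need about rational curves and pseudosections. In \S \ref{sec-trivial}, we study rational curves along which the relative tangent bundle is trivial and prove the integrability theorem. In \S \ref{sec-finite}, we treat generically finite families. In \S \ref{sec-main}, we prove the main theorem by induction and derive the applications.

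\section{Preliminaries}\label{sec-prelim}
In this section, we fix our terminology and record some standard results. Our general references are \cite{Kollar} and \cite{GHMS}. Varieties are irreducible, and $B$ always denotes a smooth projective variety of positive dimension.

\subsection*{Free rational curves} Let $X$ be a smooth projective variety. A morphism $f: \PP^1 \to X$ is {\em free} if $f^*T_X$ is globally generated and {\em very free} if $f^*T_X$ is ample. We use the following facts (see \cite[II.3, II.7 and IV.3]{Kollar}).

\begin{enumerate}
\item At a free map $f$, the scheme $\Mor(\PP^1,X)$ is smooth of dimension $\dim X - K_X \cdot f$, and evaluation at any point of $\PP^1$ is a smooth morphism to $X$.
\item If an irreducible family of maps sweeps out a dense subset of $X$, then its general member is free. If it dominates $X \times X$ by evaluation at $0$ and $\infty$, then its general member is very free.
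\item The deformations of a very free map join two general points and realize a general tangent vector. A general deformation is an embedding if $\dim X \geq 3$. If $X$ contains a very free curve, then $X$ is rationally connected and $H^0(X, \Omega_X^i)=0$ for $i>0$.
\item A stable map of genus zero whose components are free is a smooth point of the stack $\Mbar_{0,0}(X)$ and can be smoothed. If we mark a smooth point with image $x$, the same holds in the fiber of $\Mbar_{0,1}(X) \to X$ over $x$. If one component is very free, then so is the general smoothing.
\end{enumerate}

A {\em very free component} on $B$ is an irreducible component $M$ of the open subscheme of $\Mor(\PP^1,B)$ parameterizing very free maps. We say that $M$ {\em lifts} to a family $\pi: X \to B$ if some locally closed subvariety $N \subset \Mor(\PP^1,X)$ dominates $M$ under composition with $\pi$. Since $\Mor(\PP^1,X)$ has countably many components, this holds if and only if a very general member of $M$ lifts. In that case $M$ also lifts to the subvariety of $X$ swept out by $N$. It then lifts to every projective variety over $B$ that this subvariety dominates by a rational map over $B$.

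\subsection*{Pseudosections} A curve in $X$ is {\em vertical} if $\pi$ contracts it. We need two results from \cite{GHMS}.

\begin{theorem}[{\cite[Theorem 1.3 and \S 2]{GHMS}}]\label{thm-ghms}
A family $X \to B$ has a pseudosection if and only if every morphism from a smooth projective curve to $B$ lifts to $X$.
\end{theorem}

\begin{lemma}[{\cite[Lemma 3.2]{GHMS}}]\label{lem-bend}
Let $f: \PP^1 \to B$ be a morphism, let $t \in \PP^1$ and let $x \in X$. If the lifts $g$ of $f$ with $g(t)=x$ move in a positive-dimensional family, then a vertical rational curve passes through $x$.
\end{lemma}

The next lemma reduces our problem to families whose fibers are not uniruled.

\begin{lemma}\label{lem-reduction}
Suppose that a very free component $M$ lifts to a family $X \to B$ of relative dimension at most $d$ that has no pseudosection. Then $M$ lifts to a family $W \to B$ with the same two properties such that $W$ is a smooth variety and no vertical rational curve passes through a very general point of $W$.
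\end{lemma}

\begin{proof}
Let $X'$ be a resolution of the subvariety swept out by a family of lifts dominating $M$. The image of a pseudosection is a pseudosection, so $X'$ has none. Let $X' \dashrightarrow W$ be the relative maximal rationally connected fibration over the Stein factorization of $X' \to B$ \cite[IV.5.9]{Kollar}. We may assume that $W$ is smooth and projective and, after blowing up $X'$, that $X' \to W$ is a morphism. Then $M$ lifts to $W$. By \cite{GHS}, no component of a general fiber of $W \to B$ is uniruled.

Suppose that $W \to B$ has a pseudosection. By Theorem \ref{thm-ghms}, every curve mapping to $B$ lifts to $W$. The general fiber of $X' \to W$ is rationally connected, so the same theorem over the base $W$ lifts the curve to $X'$. A third application shows that $X' \to B$ has a pseudosection, which is a contradiction.
\end{proof}

\subsection*{Combs} Let $M$ and $L$ be very free components on $B$ and let $r \geq 1$. Consider the tuples
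$$(f_0, t_1, \dots, t_r, f_1, \dots, f_r) \in M \times (\PP^1)^r \times L^r$$
such that the $t_j$ are distinct and $f_j(0) = f_0(t_j)$ for $1 \leq j \leq r$. They form a nonempty smooth scheme of pure dimension
\begin{equation}\label{eq-dimS}
\dim M + r(1 + \dim L - \dim B),
\end{equation}
and its projections to $M$ and to each copy of $L$ are smooth. Choose an irreducible component $S$. A point of $S$ defines a stable map of genus zero, the {\em comb} with handle $f_0$ and teeth $f_1, \dots, f_r$. These combs are smooth points of $\Mbar_{0,0}(B)$, so they lie on a unique irreducible component. The general point of this component is a very free map from $\PP^1$, hence it determines a very free component $M'$. We say that $M'$ is {\em obtained from $M$ by attaching $r$ teeth from $L$}.

\begin{lemma}\label{lem-specialize}
Let $\pi: X \to B$ be a family.
\begin{enumerate}
\item If $M$ lifts to $X$, then every member of $M$ lifts to $X$.
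\item If $M'$ lifts to $X$, then for every comb in $S$ there are lifts $g_0, \dots, g_r$ of $f_0, \dots, f_r$ such that, for $1 \leq j \leq r$, the points $g_0(t_j)$ and $g_j(0)$ are equal or are joined by a chain of vertical rational curves. In particular, $M$ and $L$ lift to $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Composition with $\pi$ followed by stabilization is a morphism between proper stacks of stable maps, so its image is closed. Hence, if a very free component lifts, then every limit $C \to B$ of its members is the stabilization of a composite $\widetilde{C} \to X \to B$, where $\widetilde{C}$ is a nodal curve of genus zero. Each component of $C$ is the isomorphic image of a component of $\widetilde{C}$, which provides the lifts. The fiber of $\widetilde{C} \to C$ over a node is a point or a connected union of rational curves mapping to a single fiber of $\pi$. This provides the chains. The last assertion holds because $S$ dominates $M$ and $L$.
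\end{proof}

\section{Rational curves with trivial relative tangent bundle}\label{sec-trivial}
In this section, $\pi: X \to B$ is a surjective morphism of smooth projective varieties. For a very free component $M$ on $B$, we form the fiber product $M \times_B X$ using evaluation at $0$. It is smooth over $X$, hence smooth of pure dimension $\dim M + \dim X - \dim B$. Our goal is the following theorem.

\begin{theorem}\label{thm-integrable}
Assume that no vertical rational curve passes through a very general point of $X$. Suppose that a locally closed subvariety $N \subset \Mor(\PP^1,X)$ dominates a component of $M \times_B X$ under the map $g \mapsto (\pi g, g(0))$. Then $M$ lifts to a subvariety $Y \subset X$ that is generically finite over $B$.
\end{theorem}

\begin{definition}
A morphism $h: \PP^1 \to X$ is {\em relatively trivial} if $\pi h$ is very free, $\pi$ is smooth along the image of $h$, and $h^*T_{X/B}$ is a trivial bundle.
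\end{definition}

For such a map we have an exact sequence
\begin{equation}\label{eq-tangent}
0 \longrightarrow \OO_{\PP^1}^{\dim X - \dim B} \longrightarrow h^*T_X \longrightarrow (\pi h)^* T_B \longrightarrow 0.
\end{equation}
Hence, $h$ is free and $K_X \cdot h = K_B \cdot \pi h$. Ampleness and triviality of a vector bundle are open conditions in a family of nodal curves of genus zero, and both can be checked on components. Consequently, the relatively trivial maps form an open subset $\TT \subset \Mor(\PP^1,X)$, and a general smoothing of two members of $\TT$ glued at a point again belongs to $\TT$.

\begin{lemma}\label{lem-trivial}
Under the hypotheses of Theorem \ref{thm-integrable}, there is a map $g \in \TT$ with $\pi g \in M$.
\end{lemma}

\begin{proof}
Let $g \in N$ be very general and set $f = \pi g$ and $x = g(0)$. Every component of $M \times_B X$ dominates $X$, so $x$ is a very general point of $X$. In particular, $\pi$ is smooth at $x$. By generic smoothness, the map
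$$H^0(g^*T_X) \longrightarrow H^0(f^*T_B) \times_{T_{\pi(x)}B} T_xX$$
is surjective. Therefore, every section of $f^*T_B$ lifts to a section of $g^*T_X$. Since $f^*T_B$ is globally generated, $\pi$ is smooth along $g$. The same surjection shows that $V = g^*T_{X/B}$ is generated by global sections at $0$, so its summands have nonnegative degree. Hence, $H^1(V(-1))=0$, and the lifts of $f$ with value $x$ at $0$ form a scheme that is smooth of dimension $h^0(V(-1))$ at $g$. By Lemma \ref{lem-bend}, this dimension is zero. We conclude that $V$ is trivial.
\end{proof}

We next show that a relatively trivial curve can be very free only when the fibers are finite.

\begin{proposition}\label{prop-notveryfree}
Assume that no vertical rational curve passes through a very general point of $X$. If some relatively trivial map $h: \PP^1 \to X$ is very free, then $\dim X = \dim B$.
\end{proposition}

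\begin{proof}
Suppose that $\rho = \dim X - \dim B$ is positive. We may replace $\pi$ by $X \times \PP^2 \to B \times \PP^2$ and $h$ by its product with a line. After deforming $h$, we may therefore assume that it is an embedding with ample normal bundle.

We first show that a multiple of $K_{X/B} = K_X - \pi^*K_B$ is effective. Let $\FF$ be the kernel of $T_X \to \pi^*T_B$. This is a foliation of rank $\rho$. By the theorem of Campana and P\u{a}un \cite[Theorem 1.1]{CampanaPaun} together with \cite{BDPP}, if the canonical class of a foliation is not pseudoeffective, then a rational curve tangent to the foliation passes through a general point. Such a curve would be vertical, so $K_{\FF} = -c_1(\FF)$ is pseudoeffective. Since $T_X/\FF$ is a subsheaf of full rank in $\pi^*T_B$, the difference $K_{X/B} - K_{\FF}$ is effective. Hence, $K_{X/B}$ is pseudoeffective. By (\ref{eq-tangent}), it has degree zero on $h$.

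By Ottem's theorem \cite[Theorem 1]{Ottem}, a pseudoeffective divisor of degree zero on a smooth curve with ample normal bundle has numerical dimension zero. Such a divisor is numerically equivalent to an effective $\mathbb{R}$-divisor, namely the negative part of its divisorial Zariski decomposition \cite[V.1.12]{Nakayama}. Since the class of $K_{X/B}$ is rational, the coefficients can be chosen rational. Since $H^1(X,\OO_X)=0$, numerical and $\mathbb{Q}$-linear equivalence agree on $X$. We obtain a nonzero section $\sigma \in H^0(X, mK_{X/B})$ for some $m>0$.

We now reduce to the case $m=1$. Let $E$ be the divisor of $\sigma$. Since $E \cdot h = 0$, a general deformation of $h$ is disjoint from $E$. Take an irreducible component of the cyclic cover of $X$ defined by an $m$th root of $\sigma$, and resolve its singularities without modifying it over $X \setminus E$. The result is a smooth projective variety $X_1$ that is finite and \'etale over $X \setminus E$. The pullback of $K_{X/B}$ to $X_1$ has a nonzero section, hence so does $K_{X_1/B}$. Since $\PP^1$ is simply connected, $h$ lifts to $X_1$, and the lift is very free and relatively trivial. The rest of the proof uses only these properties. We replace $X$ by $X_1$ and fix a nonzero section $s \in H^0(X,K_{X/B})$.

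Let $X^{\circ} \to B^{\circ}$ be the restriction of $\pi$ to a dense open subset of $B$ over which it is smooth, and let $X^{\circ} \to T \to B^{\circ}$ be its Stein factorization. The section $s$ restricts to a holomorphic $\rho$-form on each fiber $F$ of $X^{\circ} \to T$. The classes of these forms define a nonzero holomorphic section $[s]$ of the flat bundle on $T$ with fibers $H^{\rho}(F,\CC)$. We claim that $[s]$ is flat.

Take $h$ general among its deformations. Since $H^1(h^*T_{X/B})=0$, the map $f = \pi h$ is general in its very free component $M_f$. The evaluation map $\PP^1 \times M_f \to B$ is smooth, so generic smoothness shows that the pullback $X \times_B \PP^1$ along $f$ is smooth of dimension $\rho+1$. By adjunction, its relative canonical bundle over $\PP^1$ is the pullback of $K_{X/B}$. Let $Z$ be the connected component containing the section defined by $h$ and let $q: Z \to \PP^1$ be the projection. Since $q$ has a section, its fibers are connected. The section has trivial normal bundle, so its deformations cover $Z$. The line bundle $\omega_{Z/\PP^1} \otimes q^*\OO_{\PP^1}(-1)$ has degree $-1$ on these curves, hence it has no nonzero sections. Therefore, $q_*\omega_{Z/\PP^1}$ has no summand of positive degree. By Fujita's semipositivity theorem \cite{Fujita}, it has no summand of negative degree. Hence, $q_*\omega_{Z/\PP^1}$ is trivial.

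By relative duality, $R^{\rho}q_*\OO_Z$ is trivial modulo torsion. By the Leray spectral sequence, the restriction $H^{\rho}(Z,\OO_Z) \to H^{\rho}(F,\OO_F)$ is then surjective for a general fiber $F$ of $q$. Taking complex conjugates, we find a form $\eta \in H^0(Z,\Omega_Z^{\rho})$ with $\eta|_F = s|_F$. Both $\eta$ and $s$ define global sections of the trivial bundle $q_*\omega_{Z/\PP^1}$. They agree at one point, hence everywhere. The restrictions of the cohomology class of $\eta$ to the smooth fibers form a flat section. Consequently, the covariant derivative of $[s]$ vanishes along the image of $h$ in $T$. Since the deformations of $h$ realize a general tangent vector of $X$, the claim follows.

By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Deligne}, the class of $s|_F$ is the restriction of a class in $H^{\rho}(X,\CC)$. Restriction preserves the Hodge decomposition, so $H^{\rho,0}(X) \neq 0$. This is impossible because $X$ contains a very free curve.
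\end{proof}

To apply Proposition \ref{prop-notveryfree}, we need a subvariety on which a relatively trivial curve becomes very free. For $h \in \TT$, let $p(h)$ be the number of summands of positive degree in $h^*T_X$. This is the rank of the evaluation map at $\infty$ on the sections of $h^*T_X$ that vanish at $0$. Hence, $p(h)$ is lower semicontinuous in $h$. By (\ref{eq-tangent}), every section of the ample bundle $(\pi h)^*T_B$ that vanishes at $0$ lifts to such a section. Therefore,
\begin{equation}\label{eq-p}
p(h) \geq \dim B.
\end{equation}
The next lemma uses the standard device of maximizing $p(h)$ by gluing curves (compare \cite{KMM, Shen}).

\begin{lemma}\label{lem-leaf}
Suppose that $h \in \TT$ attains the maximal value $p$ of $p(h)$ on $\TT$. Then there are a subvariety $Y \subset X$ of dimension $p$ dominating $B$ and an irreducible family $R \subset \TT$ containing $h$ such that
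\begin{enumerate}
\item every member of $R$ maps to $Y$, and $R$ dominates $Y \times Y$ by evaluation at $0$ and $\infty$;
\item $\dim R \geq p - K_X \cdot h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\TT' \subset \TT$ be the open subset where the maximum is attained. For $u \in \TT'$ and $a \in \{0,\infty\}$, let $D_a(u)$ be the connected component containing $u$ of the locus of $v \in \TT'$ with $v(a)=u(a)$. It is smooth of dimension $-K_X \cdot u$. Evaluation at the other point of $\{0, \infty\}$ has constant rank $p$ on $D_a(u)$.

The pairs $(u,v) \in D_0(h) \times \TT'$ with $u(\infty)=v(\infty)$ form a scheme that is smooth over $D_0(h)$. Let $P$ be the connected component containing $(h,h)$. It contains $(u,u)$ for every $u \in D_0(h)$, and therefore contains $\{u\} \times D_{\infty}(u)$.

Set $x = h(0)$. For $(u,v) \in P$, glue $u$ and $v$ at $\infty$ and mark the point $0$ on the first component. These stable maps are smooth points of the fiber of $\Mbar_{0,1}(X)$ over $x$, so they lie on a unique irreducible component of the fiber. Let $Y$ be the locus swept out by this component. The general member has irreducible domain and belongs to $\TT$. Hence, $Y$ is irreducible, and its dimension is the rank of the evaluation map on the deformations of this member that fix $x$. By maximality, $\dim Y \leq p$. On the other hand, $Y$ contains $u(\infty)$ for every $u \in D_0(h)$, so $\dim Y = p$ and these points are dense in $Y$. By the lifting of sections used for (\ref{eq-p}), the map $u \mapsto \pi u(\infty)$ from $D_0(h)$ to $B$ is smooth. Thus, $Y$ dominates $B$.

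Let $R$ be the closure in $\TT'$ of the image of $P$ under the second projection. Its members map to $Y$. For $u \in D_0(h)$, the fiber of $R$ over $u(\infty)$ under evaluation at $\infty$ contains $D_{\infty}(u)$. This locus has dimension $-K_X \cdot h$, and its values at $0$ form a set of dimension $p$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-integrable}]
By Lemma \ref{lem-trivial}, $\TT$ is nonempty. Choose $h \in \TT$ with $p = p(h)$ maximal. After deforming $h$, we may assume that no vertical rational curve passes through $h(0)$. Let $Y$ and $R$ be as in Lemma \ref{lem-leaf} and let $Y' \to Y$ be a resolution. If an irreducible family of vertical rational curves covered a dense subset of $Y$, then by specialization there would be a vertical rational curve through every point of $Y$, including $h(0)$. Hence, no vertical rational curve passes through a very general point of $Y'$.

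Let $v \in R$ be general and let $v'$ be its lift to $Y'$. These lifts form a family of dimension $\dim R$ that dominates $Y' \times Y'$. Therefore, $v'$ is very free and
$$p - K_{Y'} \cdot v' \geq \dim R \geq p - K_X \cdot h.$$
By (\ref{eq-tangent}), this says that $\deg v'^*T_{Y'} \geq \deg (\pi v)^*T_B$. Now consider the map
$$v'^*T_{Y'} \longrightarrow (\pi v)^*T_B.$$
Since $v'$ passes through a general point of $Y'$, this map is generically surjective and $v'^*T_{Y'}$ is a subsheaf of $v^*T_X$. Its kernel is thus a subsheaf of the trivial bundle $v^*T_{X/B}$ and has degree at most zero. Comparing degrees, we see that the map is surjective and that its kernel has degree zero. A subsheaf of degree zero in a trivial bundle on $\PP^1$ is trivial. Hence, $v'$ is relatively trivial for $Y' \to B$. By Proposition \ref{prop-notveryfree}, $p = \dim B$.

By (\ref{eq-p}), every member of $\TT$ now attains the maximum. Apply Lemma \ref{lem-leaf} to the map $g$ of Lemma \ref{lem-trivial}. We obtain a subvariety $Y$ that is generically finite over $B$ and an irreducible family $R$ of curves covering $Y$ with
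$$\dim R \geq \dim B - K_B \cdot \pi g = \dim M.$$
Since $g \in R$, composition with $\pi$ maps $R$ to $M$. A curve through a general point of $B$ has only finitely many lifts to $Y$, so this map is generically finite onto its image. Hence, it is dominant, and $M$ lifts to $Y$.
\end{proof}

\section{Generically finite families}\label{sec-finite}
In this section, we find a single very free component that detects rational sections of all generically finite families. The argument rests on the following theorem of Koll\'ar, in which the curve depends on the open set.

\begin{theorem}[{\cite[Theorem 1.1]{KollarPi1}}]\label{thm-kollar}
Let $B$ be rationally connected and let $U \subset B$ be a dense open subset. Then there is a very free map $f: \PP^1 \to B$ meeting $U$ such that $f^{-1}(U) \to U$ is surjective on \'etale fundamental groups.
\end{theorem}

By a {\em cover} of $B$, we mean a projective variety with a surjective, generically finite morphism to $B$.

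\begin{lemma}\label{lem-maximalcover}
Let $M$ be a very free component. There is a cover $X_0 \to B$ such that the function field of every cover to which $M$ lifts embeds in $\CC(X_0)$ over $\CC(B)$.
\end{lemma}

\begin{proof}
Let $c$ be the number of irreducible components of a general fiber of the evaluation map $M \to B \times B$. We first show that a cover $\pi: X \to B$ to which $M$ lifts has degree at most $c$.

Let $N \subset \Mor(\PP^1,X)$ dominate $M$. After shrinking $N$, we may assume that $\pi$ is \'etale at $g(0)$ for every $g \in N$. Then $g$ is determined by $\pi g$ and $g(0)$. After shrinking again, we may assume that $N \to M$ is \'etale. Since $N$ dominates $B \times B$, it dominates $X \times X$. Let $(b,b') \in B \times B$ be general and fix a point $x \in X$ over $b$. For each point $x'$ over $b'$, the fiber of $N$ over $(x,x')$ maps onto a nonempty open subset of the fiber of $M$ over $(b,b')$. These open subsets are pairwise disjoint because a lift through $x$ is unique. Hence, there are at most $c$ points $x'$.

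Among the covers to which $M$ lifts, choose $X_0$ of maximal degree. If $M$ lifts to another cover $X$, then it lifts to $X_0 \times_B X$, hence to an irreducible component of the fiber product that dominates $B$. By maximality, this component is birational to $X_0$. Since it dominates $X$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop-base}
Let $B$ be rationally connected. There is a very free component $L$ such that every family of relative dimension at most $0$ to which $L$ lifts has a rational section.
\end{proposition}

\begin{proof}
Choose any very free component $M_1$ and let $X_0$ be the cover given by Lemma \ref{lem-maximalcover}. Let $U \subset B$ be a dense open subset over which $X_0$ is finite and \'etale. Let $f$ be the map given by Theorem \ref{thm-kollar} and let $M_2$ be its very free component. Let $L$ be obtained from $M_2$ by attaching one tooth from $M_1$.

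Suppose that $L$ lifts to a family of relative dimension at most $0$. The subvariety swept out by an irreducible family of lifts dominating $L$ is a cover, and we need to show that it has degree one. Let $X$ be the normalization of $B$ in its function field. Then $L$ lifts to $X$. By Lemma \ref{lem-specialize}, both $M_1$ and the map $f$ lift to $X$. By the choice of $X_0$, the restriction of $X$ to $U$ is a connected finite \'etale cover. Its pullback to $f^{-1}(U)$ is connected and has a section. Hence, its degree is one.
\end{proof}

\section{Rational curves that detect pseudosections}\label{sec-main}
In this section, we prove the main theorem and give its applications.

\begin{definition}
A very free component $M$ {\em detects pseudosections in dimension $d$} if every family of relative dimension at most $d$ to which $M$ lifts has a pseudosection.
\end{definition}

Let $B$ be rationally connected and let $L$ be as in Proposition \ref{prop-base}. Set $M_0 = L$, and for $d \geq 1$ let $M_d$ be obtained from $M_{d-1}$ by attaching $d+1$ teeth from $L$. If $\beta$ is the class of the curves in $L$, then the curves in $M_d$ have class
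$$(1 + 2 + \cdots + (d+1))\beta = \binom{d+2}{2}\beta.$$

\begin{theorem}\label{thm-main}
For every $d \geq 0$, the component $M_d$ detects pseudosections in dimension $d$.
\end{theorem}

\begin{proof}
We use induction on $d$, following the scheme of \cite[\S 3]{GHMS} with Theorem \ref{thm-integrable} in place of their lemma on triangles. The case $d=0$ is Proposition \ref{prop-base}. Let $d \geq 1$ and suppose that $M_d$ lifts to a family $\pi: X \to B$ of relative dimension at most $d$ with no pseudosection. By Lemma \ref{lem-reduction}, we may assume that $X$ is a smooth variety and that no vertical rational curve passes through a very general point of $X$.

Let $S$ be the family of combs used to define $M_d$. Choose a countable algebraically closed field $k \subset \CC$ over which $\pi$, $L$, $M_{d-1}$ and $S$ are defined. Call a complex point of a variety over $k$ {\em generic} if it lies on no proper subvariety defined over $k$. The components of the space of vertical rational curves are defined over $k$, so no vertical rational curve passes through a generic point of $X$.

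Take a generic point $(f_0,t_1,\dots,t_{d+1},f_1,\dots,f_{d+1})$ of $S$ and let $g_0,\dots,g_{d+1}$ be the lifts given by Lemma \ref{lem-specialize}. The Zariski closure of $g_0$ over $k$ dominates $M_{d-1}$. If it swept out a proper subvariety of $X$, then this subvariety would have relative dimension at most $d-1$, and by induction it would contain a pseudosection. Hence, it sweeps out $X$. Consequently, $g_0(t)$ is a generic point of $X$ whenever $t$ is transcendental over $k(g_0)$. For such a $t$, Lemma \ref{lem-bend} shows that $g_0$ is isolated among the lifts of $f_0$ that have the same value at $t$. The fiber of $\pi$ over $f_0(t)$ has dimension at most $d$, so the space of lifts of $f_0$ has dimension at most $d$ at $g_0$. In particular,
$$\trdeg \big( k(g_0)/k(f_0) \big) \leq d.$$

Set $\tau_j = (t_j,f_j)$ and $K_j = k(f_0,\tau_1,\dots,\tau_j)$. By (\ref{eq-dimS}), each extension $K_j/K_{j-1}$ has transcendence degree $1 + \dim L - \dim B$. The numbers $\trdeg(K_j(g_0)/K_j)$ for $0 \leq j \leq d+1$ form a nonincreasing sequence of integers between $0$ and $d$. Hence, two consecutive terms are equal, and for some $j \geq 1$ we have
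$$\trdeg \big( K_j(g_0)/K_{j-1}(g_0) \big) = 1 + \dim L - \dim B.$$
Once $f_0$ and $t_j$ are given, the tooth $f_j$ varies in a space of dimension $\dim L - \dim B$. It follows that $t_j$ is transcendental over $k(g_0)$ and that $f_j$ has transcendence degree $\dim L - \dim B$ over $k(g_0,t_j)$. Therefore, $x = g_0(t_j)$ is a generic point of $X$, and the point $(f_j,x) \in L \times_B X$ has transcendence degree $\dim X + \dim L - \dim B$ over $k$. It is thus a generic point of a component of $L \times_B X$.

No vertical rational curve passes through $x$, so Lemma \ref{lem-specialize} gives $g_j(0)=x$. Hence, the Zariski closure of $g_j$ over $k$ dominates a component of $L \times_B X$. By Theorem \ref{thm-integrable}, $L$ lifts to a subvariety of $X$ that is generically finite over $B$. By Proposition \ref{prop-base}, $\pi$ has a rational section. This contradiction completes the induction.
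\end{proof}

Theorem \ref{thm-main} is the implication from (1) to (3) in the main theorem. The implication from (3) to (2) is part of Theorem \ref{thm-ghms}, and (2) clearly implies (1). The next proposition shows that the hypothesis on $B$ is necessary.

\begin{proposition}\label{prop-converse}
Suppose that $B$ is not rationally connected and let $N \subset \Mor(\PP^1,B)$ be irreducible. Then there is a family $X \to B$ of relative dimension at most $0$ with no pseudosection to which the general member of $N$ lifts.
\end{proposition}

\begin{proof}
If the curves in $N$ sweep out a proper subvariety of $B$, take $X$ to be this subvariety. Otherwise, let $B \dashrightarrow Q$ be the maximal rationally connected fibration. The variety $Q$ has positive dimension and is not uniruled \cite{GHS}, so the general member of $N$ maps to a point of $Q$. Choose $a \in \CC(Q)$ that is not a square. Since $\CC(Q)$ is algebraically closed in $\CC(B)$, the normalization $X$ of $B$ in $\CC(B)(\sqrt{a})$ is an irreducible double cover. The function $a$ is constant on the general member of $N$, so this member lifts to $X$.
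\end{proof}

\subsection*{Applications of Theorem \ref{thm-main}} We first show that $\CC(t)$ can be replaced by the function field of any fixed curve.

\begin{corollary}\label{cor-onefield}
Let $B$ be rationally connected, let $C$ be a smooth projective curve and let $K = \CC(C)$. A family $\pi: X \to B$ has a pseudosection if and only if $X(K) \to B(K)$ is surjective.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{thm-ghms}. Conversely, assume that every morphism $C \to B$ lifts. By Theorem \ref{thm-main}, it suffices to lift an arbitrary very free map $f: \PP^1 \to B$.

Fix a point $c \in C$ and a finite map $u: C \to \PP^1$ of degree greater than twice the genus of $C$. Let $\mathcal{C} \to \mathbb{A}^1$ be the blowup of $C \times \mathbb{A}^1$ at $(c,0)$. Identify its fiber $\mathcal{C}_0$ with the union of $C$ and $\PP^1$ glued at $c$ and $u(c)$. The maps $fu$ and $f$ define a morphism $\varphi: \mathcal{C}_0 \to B$. Since $H^1(C,(fu)^*T_B(-c))$ and $H^1(\PP^1,f^*T_B)$ vanish, so does $H^1(\mathcal{C}_0,\varphi^*T_B)$. Hence, $\varphi$ extends to a morphism $\mathcal{C}_T \to B$ over an \'etale neighborhood $T$ of $0$.

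The general fiber of $\mathcal{C}_T \to T$ is $C$, so it lifts to $X$. The lifts are parameterized by countably many varieties, and one of them dominates $T$. Therefore, after a finite base change to a smooth curve $T' \to T$, the morphism $\mathcal{C}_{T'} \to B$ lifts to a rational map to $X$. The surface $\mathcal{C}_{T'}$ is smooth at the generic point of the component $\PP^1$ of a special fiber, so the rational map is defined there. Its restriction gives a lift of $f$.
\end{proof}

Over an arbitrary base, rational curves detect pseudosections along the maximal rationally connected fibration.

\begin{corollary}\label{cor-mrc}
Let $\pi: X \to B$ be a family and let $F$ be a very general fiber of the maximal rationally connected fibration of $B$. Every morphism $\PP^1 \to B$ that meets $F$ lifts to $X$ if and only if $\pi^{-1}(F) \to F$ has a pseudosection.
\end{corollary}

\begin{proof}
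The fiber $F$ is smooth, projective and rationally connected, and it contains every rational curve that meets it \cite[IV.5]{Kollar}. If $F$ is a point, there is nothing to prove. Otherwise, apply the main theorem over $F$.
\end{proof}

Finally, we apply the theorem to finite group actions.

\begin{corollary}\label{cor-equivariant}
Let a finite group $G$ act on a projective variety $Y$. The following are equivalent.
\begin{enumerate}
\item Every smooth, connected, projective curve $D$ with a faithful action of $G$ and $D/G \cong \PP^1$ admits a $G$-equivariant morphism to $Y$.
\item The variety $Y$ contains a $G$-invariant rationally connected subvariety.
\end{enumerate}
\end{corollary}

\begin{proof}
If $Y' \subset Y$ is invariant and rationally connected, then $(D \times Y')/G \to D/G$ has a section by \cite{GHS}. Such a section gives an equivariant morphism $D \to Y'$. Hence, (2) implies (1).

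Assume (1). Let $V$ be a faithful representation of $G$ of positive dimension and let $V^{\circ}$ be the open subset on which $G$ acts freely. Let $B$ be a smooth projective compactification of $V^{\circ}/G$. It is unirational, hence rationally connected. Let $X \to B$ be a projective compactification of $(V^{\circ} \times Y)/G \to V^{\circ}/G$, let $d = \dim Y$, and let $f \in M_d$ be very general.

For a proper subgroup $H \subset G$, the normalization of $B$ in $\CC(V)^H$ has no pseudosection. By Theorem \ref{thm-main}, $f$ does not lift to it. Hence, the pullback of the $G$-cover $V^{\circ} \to V^{\circ}/G$ by $f$ is connected. Let $D$ be its smooth projective model. An equivariant morphism $D \to Y$, together with the equivariant map $D \dashrightarrow V^{\circ}$, gives a lift of $f$ to $X$. By Theorem \ref{thm-main}, $X$ has a pseudosection.

The preimage of the pseudosection in $V^{\circ} \times Y$ has irreducible, rationally connected general fibers over $V^{\circ}$. It therefore has a unique irreducible component dominating $V^{\circ}$. This component is $G$-invariant, and its projective models are rationally connected by \cite{GHS}. The closure of its image in $Y$ is the required subvariety.
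\end{proof}

\end{document}
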